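\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{exe}[lem]{Examples}
\newcommand{\ph}{\varphi}

\title{\bf Directed animals above a triangulation,\\ and the golden ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Above any triangulation of the plane lies a three-dimensional directed lattice. Give area $d-1$ to a cell above a vertex of degree $d$. We prove that the growth constant of directed animals on this lattice is exactly the golden ratio $\ph$ whenever the triangulation is amenable and has bounded degrees, in particular whenever it is doubly periodic. In terms of the hard particle gas, the activities $-\ph^{1-d}$ are critical on all these graphs; this gives a sharp Lov\'asz local lemma for them. The triangular lattice case was derived by Dhar from Baxter's solution of the hard hexagon model. Our proof uses neither integrability nor symmetry. We also show that on a periodic triangulation with even degrees, the gas with the conjugate positive activities $\ph^{d-1}$ is never exponentially mixing.
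\end{abstract}

\section{Introduction}

\subsection{Directed animals above a triangulation}

Throughout the paper
\[\ph=\frac{1+\sqrt5}{2},\qquad x=\frac1\ph,\qquad\text{so that}\quad x+x^2=1.\]
All graphs are simple. For a set $X$ of vertices of $G$, we write $N[X]$ for $X$ together with its neighbors, and $G-X$ for the graph obtained by deleting $X$.

A \emph{triangulation of the sphere} is finite and has at least four vertices. A \emph{plane triangulation} $T$ is an infinite triangulation of the whole plane, each compact set meeting finitely many edges. It is \emph{amenable} if $\inf |N[X]\setminus X|/|X|=0$, the infimum being over finite non-empty sets $X$. A doubly periodic triangulation is amenable and has bounded degrees.

\begin{defi}
Let $T$ be a plane triangulation with a proper coloring $c$ by $\mathbb Z/q\mathbb Z$. The directed lattice $\vec T$ has as vertices the pairs $(v,h)$ with $v\in T$, $h\in\mathbb Z$ and $h\equiv c(v)$ modulo $q$. There is an edge from $(v,h)$ to $(w,h')$ when $w\in N[v]$ and $0<h'-h\le q$.

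A \emph{directed animal} (DA) is a finite set of vertices of $\vec T$, called cells, all accessible from one of them, the source, by directed paths staying in the set. The \emph{area} of the cell $(v,h)$ is $\deg v-1$. The area of a DA is the total area of its cells.
\end{defi}

Let $a_n(s)$ be the number of DA of area $n$ with a given source above $s$. The \emph{growth constant} is
\[g(T)=\limsup_{n\to\infty}a_n(s)^{1/n}.\]
It depends neither on $s$ nor on the coloring (Lemmas \ref{bij} and \ref{super}). For the triangular lattice with its three colors, $\vec T$ is $\mathbb Z^3$ with the seven steps in $\{0,1\}^3\setminus\{0\}$, and every cell has area $5$.

\subsection{Contents}

Counting DA amounts to computing the density of a gas at a negative value of its parameter. This idea of Dhar \cite{Dhar} was developed by Bousquet-M\'elou \cite{BM} and by Bousquet-M\'elou \& Conway \cite{BMC}. Le Borgne \& Marckert \cite{LM} established it on general acyclic graphs. On the two-dimensional lattices solved in these works, the gas lives on a line and a finite transfer matrix finishes the computation.

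In three dimensions the gas lives on a two-dimensional graph, and even the growth constant is usually out of reach. As far as we know, the only lattice solved so far, up to simple substitutions, is that of Dhar \cite{Dhar}. Its gas is the hard hexagon model, which Baxter \cite{Bax} solved by means of the Yang--Baxter equation.

We show that the growth constant found there is one instance of a general fact about triangulations. Our main result (Theorem \ref{main}) is that
\begin{center}
\emph{$g(T)\le\ph$ for every plane triangulation $T$,\\ with equality if $T$ is amenable and has bounded degrees.}
\end{center}

In Section \ref{heaps}, we recall how DA, heaps of pieces and the hard particle gas are related.

In Section \ref{sphere}, we study the gas with activities $-x^{\deg v-1}$ on a triangulation of the sphere. The series of heaps diverges if at most one vertex is deleted, and converges as soon as any two vertices are deleted (Theorem \ref{finite}).

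In Section \ref{plane}, we deduce the main result. The upper bound follows from the convergence just mentioned. For the lower bound we close a large polygon of $T$ into a sphere, and find that its boundary has a sizeable influence on every interior vertex. We show that this is impossible if $g(T)<\ph$ and $T$ is amenable. A sharp local lemma follows (Corollary \ref{lll}).

In Section \ref{positive}, we change $\sqrt5$ into $-\sqrt5$. If all degrees are even, the activities become positive. We prove that the resulting gas fails to mix exponentially on every periodic triangulation of this kind (Theorem \ref{pos}).

\subsubsection*{Related work on thresholds and on the golden ratio}

Shearer \cite{Sh} and Scott \& Sokal \cite{SS} identified the domain of validity of the local lemma with the domain of convergence of the gas. Its boundary is known explicitly for regular trees. For lattices other than the triangular one, it is in general known only through bounds and numerical estimates; see \cite{SS} and the recent \cite{Hier}.

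The role of $\ph$ for triangulations goes back to the chromatic identities of Tutte \cite{Tutte}; see also Fendley \& Krushkal \cite{FK}. Fidkowski, Freedman, Nayak, Walker \& Wang \cite{FFNWW} connected these identities with critical hard hexagons through the Fibonacci state sum. Our activities are the Galois conjugates of the weights of that state sum, written on an arbitrary triangulation. The identities in Lemma \ref{wheel} and Theorem \ref{finite}$(i)$ belong to this theory. We do not claim them as new, and we prove them from scratch.

Vanhove et al.\ \cite{Van} give physical arguments that such state sums are critical or break a symmetry; see also \cite{AFM}. Theorems \ref{main} and \ref{pos} are rigorous statements of this type.

\section{DA, heaps and the gas at negative activity}\label{heaps}

\subsection{Heaps and clusters}

The material of this subsection is classical \cite{CF,Vi,SS}. A \emph{heap} over a graph is a word in its vertices, considered up to commutation of distinct non-adjacent letters. Its letters are called \emph{pieces}. They are partially ordered: one piece precedes another if it does so in all the words representing the heap. Heaps are multiplied by concatenation. A \emph{pyramid} is a heap with a single minimal piece, its \emph{base}.

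Let $\Lambda$ be a finite graph with weights $t_v>0$. The weight $t^H$ of a heap $H$, or of a set of vertices, is the product of the weights of its elements. Subgraphs inherit their weights. The partition function of the gas with activities $-t_v$ is
\[Z(\Lambda)=\sum_{I\text{ independent}}(-1)^{|I|}t^I .\]
We use two standard facts.
\begin{itemize}
\item[(H1)] The heaps whose minimal pieces are all at vertices of $X$, the empty heap included, have generating function $Z(\Lambda-X)/Z(\Lambda)$ \cite{CF,Vi}.
\item[(H2)] The total weight of all heaps is finite if and only if $Z(\Lambda-X)>0$ for every $X$ \cite{SS}. We then call $\Lambda$ \emph{convergent}.
\end{itemize}
Set $Q_v^\Lambda=Z(\Lambda-v)/Z(\Lambda)$. By (H1), $Q_v^\Lambda-1$ is the weight of the pyramids based at $v$. It is therefore non-negative and increasing in $\Lambda$, as long as $\Lambda$ is convergent.

Expand $-\log Z(\Lambda)=\sum_m\nu(m)\,t^m$ over non-zero multi-indices $m=(m_v)$. Applying $t_v\,\partial/\partial t_v$ to the left side gives $Q_v^\Lambda-1$. Hence
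\begin{equation}\label{root}
m_v\,\nu(m)=\#\{\text{pyramids based at $v$ with $m_u$ pieces at $u$, for each $u$}\}.
\end{equation}
So $\nu(m)\ge0$, and $\nu(m)$ depends only on the graph induced on the support of $m$. We call $m$ a \emph{cluster}, and $\nu(m)t^m$ its \emph{mass}. Let $\mu_\Lambda(X)$ be the total mass of the clusters of $\Lambda$ whose support meets $X$. Let $\mu_\Lambda(X,Y)$ be the total mass of those meeting both $X$ and $Y$. For convergent $\Lambda$,
\begin{equation}\label{mass}
\frac{Z(\Lambda-X)}{Z(\Lambda)}=e^{\mu_\Lambda(X)}\le\prod_{v\in X}Q_v^\Lambda .
\end{equation}

We shall cut pyramids as follows. Fix a vertex $s$ and a set $W\not\ni s$. In a pyramid $P$ based at $s$, let $U$ consist of the pieces at vertices of $W$ and of all the pieces that follow one of them. Then $P=P_0U$.
\begin{itemize}
\item[(H3)] The map $P\mapsto(P_0,U)$ is a bijection onto the following pairs. The heap $P_0$ is a pyramid over $\Lambda-W$ based at $s$. The heap $U$ has all its minimal pieces in $X(P_0)$, the set of vertices of $W$ adjacent to the support of $P_0$.
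\end{itemize}

\subsection{DA are pyramids}

Give area $\deg v-1$ to a piece at $v$.

\begin{lem}\label{bij}
The DA with a given source above $s$ are in area-preserving bijection with the pyramids over $T$ based at $s$.
\end{lem}

\begin{proof}
Two cells above equal or adjacent vertices have different heights. Listing the cells by increasing height therefore gives a well-defined heap. It is a pyramid, since every cell other than the source has a father. A cell $(v,h)$ has a father exactly when there are lower cells above $N[v]$, and $h$ is the least integer congruent to $c(v)$ that exceeds all their heights. This rule recovers the heights from the pyramid, and it turns any pyramid into a DA.
\end{proof}

\begin{lem}\label{super}
The map $(P,P')\mapsto PP'$ is injective on pairs of pyramids based at $s$ with prescribed areas. The constant $g(T)$ does not depend on $s$, and $a_n(s)\le g(T)^n$ for all $n$ and $s$.
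\end{lem}

\begin{proof}
In the pyramid $PP'$, the factor $P'$ consists of one piece at $s$ and all the pieces following it. The pieces at $s$ are totally ordered, so $P'$ is determined by its area. Thus $a_{jn}(s)\ge a_n(s)^j$, which gives the bound. If $s$ and $v$ are adjacent, $P\mapsto sP$ sends the pyramids based at $v$ injectively to pyramids based at $s$. So the growth constant is the same at all vertices.
\end{proof}

\section{The golden gas on a triangulation of the sphere}\label{sphere}

From now on, every triangulation carries the \emph{golden weights}
\[t_v=x^{\deg v-1}.\]
The weights are not recomputed when vertices are deleted.

\begin{theo}\label{finite}
Let $G$ be a triangulation of the sphere.
\begin{itemize}
\item[$(i)$] There is a number $A=A(G)>0$ such that $Z(G)=-(1+x^2)A$, and $t_v\,Z(G-N[v])=A$ for every vertex $v$.
\item[$(ii)$] We have $Z(G-X)<0$ if $|X|\le1$, and $Z(G-X)>0$ if $|X|\ge2$. In particular, $G-X$ is convergent if and only if $|X|\ge2$.
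\end{itemize}
\end{theo}

For the octahedron, for instance, $Z(G)=1-6x^3+3x^6$ and $A=x^3-x^6$.

We shall use the inclusion-exclusion formula, valid in any weighted graph,
\begin{equation}\label{ie}
Z(G-X)=\sum_{I\subset X,\ I\text{ independent}}t^I\,Z(G-N[I]).
\end{equation}

\subsection{Removing a vertex of small degree}

For a set $S$ of vertices let $w_G(S)=(-1)^{|S|}t^S$ if $S$ is independent, and $w_G(S)=0$ otherwise. A face has at most one corner in an independent set, so in the first case
\begin{equation}\label{faces}
w_G(S)=(-1/x)^{|S|}\;x^{\#\{\text{faces with a corner in }S\}} .
\end{equation}
The \emph{link} of a vertex $c$ is the cycle formed by its neighbors. Call $c$ \emph{reducible} if its degree $d$ is at most $5$ and its link has no chord in $G$. For a triangulation $\tau$ of the link by diagonals, let $G_\tau$ be obtained by deleting $c$ and inserting $\tau$. If $c$ is reducible and $G$ has at least five vertices, then $G_\tau$ is again a triangulation of the sphere. We give it its own golden weights.

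\begin{lem}\label{wheel}
In this situation, for every set $S$ not containing $c$,
\[w_G(S)+w_G(S\cup\{c\})=\alpha_d\sum_\tau w_{G_\tau}(S),\qquad \alpha_3=x,\quad\alpha_4=x^2,\quad\alpha_5=\frac{x^2}{\sqrt5}.\]
\end{lem}

\begin{proof}
We may assume that $S$ is independent in $G$. Let $I$ be its trace on the link. By \eqref{faces}, only the contributions of the inside of the link have to be compared. On the left, this contribution is $1-x^{d-1}$ if $I$ is empty, and $x^{2|I|}$ otherwise. On the right, it is $\alpha_d$ times the sum of $x^{\#\{\text{triangles of $\tau$ touching }I\}}$ over the $\tau$ in which $I$ is independent. These sums are
\[
\begin{array}{c|ccc}
 & |I|=0 & |I|=1 & |I|=2\\ \hline
d=3 & 1 & x & \\
d=4 & 2 & x+x^2 & x^2\\
d=5 & 5 & 2x+2x^2+x^3 & x^2+2x^3
\end{array}
\]
The lemma follows from $x+x^2=1$, $\;1-x^3=2x^2$, $\;1-x^4=\sqrt5\,x^2$ and $2+x^3=1+2x=\sqrt5$.
\end{proof}

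\begin{lem}\label{red}
For every vertex $u$ of $G$, there is a reducible vertex $c\ne u$.
\end{lem}

\begin{proof}
Consider the discs bounded by a $3$-cycle whose interior contains some vertex, but not $u$. The complement of a face incident to $u$ is one of them. Let $D$ be a minimal one. The part of $G$ drawn in $D$ is a triangulation of the sphere, in which $\sum(6-\deg)=12$. The three boundary vertices contribute at most $9$, so some interior vertex $c$ has degree at most $5$.

Suppose that $ab$ is a chord of the link of $c$. It lies in $D$, because $G$ is simple. The cycle $abc$ then bounds a smaller disc in $D$ with a neighbor of $c$ in its interior. This contradicts minimality.
\end{proof}

\subsection{Proof of Theorem \ref{finite}}

We use induction on the number of vertices. For $K_4$ all weights are $x^2$, and $Z(K_4-X)=1-(4-|X|)x^2$. Both statements hold with $A=x^2$, since $x^4-3x^2+1=0$. Now let $G$ have at least five vertices.

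$(i)$ Given $u$, choose a reducible $c\neq u$. Sum Lemma \ref{wheel} over all $S$, and then over all $S\ni u$. With $A=\alpha_d\sum_\tau A(G_\tau)>0$, this gives $Z(G)=-(1+x^2)A$ and $t_uZ(G-N[u])=A$. The first equality shows that $A$ does not depend on $u$.

$(ii)$ We first show that $Z(G-N[I])>0$ for every non-empty independent set $I$. Let $c$ be reducible.

If $c\in I$, then $G-N[I]$ is obtained from any $G_\tau$ by deleting a set that contains the link of $c$, and the remaining weights agree. The induction hypothesis applies.

If $c\notin I$, sum Lemma \ref{wheel} over all $S\supset I$. This expresses $Z(G-N[I])$ as a combination, with positive coefficients, of the numbers $Z(G_\tau-N[I])$ for the $\tau$ in which $I$ is independent. Here $N[I]$ is taken in $G_\tau$. By the table above there is at least one such $\tau$, and these numbers are positive by induction.

Now \eqref{ie} and $(i)$ give
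\begin{equation}\label{clique}
Z(G-X)\ge(|X|-1-x^2)\,A,\qquad\text{with equality if $X$ is a clique or is empty.}
\end{equation}
This proves $(ii)$. \qed

\begin{cor}\label{face}
If $uvw$ is a face of $G$, then $Z(G-u-v)=xA$ and $Q_w^{G-u-v}=\ph^2$. Hence $Q_w^\Lambda\le\ph^2<e$ for every induced subgraph $\Lambda$ of $G-u-v$ containing $w$.
\end{cor}

\begin{proof}
By \eqref{clique}, $Z(G-u-v)=(1-x^2)A=xA$ and $Z(G-u-v-w)=(2-x^2)A=A/x$.
\end{proof}

\section{The growth constant above a plane triangulation}\label{plane}

\begin{theo}\label{main}
Let $T$ be a plane triangulation.
\begin{itemize}
\item[$(i)$] Every finite induced subgraph of $T$ is convergent for the golden weights of $T$, and $a_n(s)\le\ph^n$ for all $n$ and $s$.
\item[$(ii)$] If $T$ is amenable and has bounded degrees, then $g(T)=\ph$.
\end{itemize}
\end{theo}

\subsection{Consequences of Theorem \ref{main}}

\begin{cor}\label{lll}
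Let $(E_v)$ be events indexed by finitely many vertices of a plane triangulation $T$. Assume that each $E_v$ is independent of the family $(E_w)_{w\notin N[v]}$. If
\[\mathbb P(E_v)\le\ph^{1-\deg v}\qquad\text{for all }v,\]
then with positive probability none of the events occurs. If $T$ is amenable and has bounded degrees, the statement becomes false when the bound is multiplied by any constant $\lambda>1$.
\end{cor}

\begin{proof}
By Shearer's theorem \cite{Sh,SS}, the conclusion holds for all such families on a finite graph $\Lambda$ with $\mathbb P(E_v)\le t_v$ if and only if $\Lambda$ is convergent for the weights $t_v$. The first assertion is thus Theorem \ref{main}$(i)$.

Let $\Delta$ bound the degrees. For the weights $\lambda t_v$, the pyramids of area $n$ based at $s$ weigh at least $a_n(s)x^n\lambda^{n/\Delta}$ in total. By Theorem \ref{main}$(ii)$, this exceeds $1$ for some $n$. These pyramids and their products lie over a finite subgraph, which is then not convergent by Lemma \ref{super}.
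\end{proof}

\begin{exe}
For the triangular lattice, the DA on $\mathbb Z^3$ with seven steps, counted by number of cells, have growth constant $\ph^5=(11+5\sqrt5)/2$. Forbidding the step $(1,1,1)$ leaves the pyramids in which no piece rests directly on a piece at the same vertex. All pyramids arise from these by the substitution $t\mapsto t/(1-t)$. We recover Dhar's constant $\ph^5-1=(9+5\sqrt5)/2$ without Baxter's solution.

On the Union Jack lattice, with degrees $4$ and $8$, the point $(\ph^{-3},\ph^{-7})$ is on the boundary of the domain of convergence of the gas. On the barycentric subdivision of the triangular lattice, with degrees $4$, $6$ and $12$, the same holds for $(\ph^{-3},\ph^{-5},\ph^{-11})$. The theorem applies equally to a Penrose rhombus tiling in which each rhombus is cut along an arbitrary diagonal.
\end{exe}

\subsection{Proof of Theorem \ref{main}}

A cycle $Y$ of $T$ bounds a closed disc. We call the graph drawn in this disc the \emph{polygon} $\Pi$ of $Y$.

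$(i)$ Any finite set of vertices is interior to some polygon $\Pi$. Join a new vertex $o$ to all of $Y$. This gives a triangulation of the sphere $G$ in which the interior vertices keep their degrees. So $\Pi-Y=G-N[o]$ is convergent by Theorem \ref{finite}.

The products of $j$ pyramids of area $n$ based at $s$ are distinct, and they lie over a finite set that does not depend on $j$. Their total weight $(a_n(s)x^n)^j$ is therefore bounded in $j$. Hence $a_n(s)x^n\le1$.

$(ii)$ This follows from $(i)$ and the next two statements. \qed

\begin{pro}\label{depth}
Suppose that $T$ has bounded degrees and that $g(T)<\ph$. Then there is a constant $C$ such that every vertex enclosed by a cycle of length $k$ is within distance $Ck^{3/4}$ of that cycle.
\end{pro}

\begin{lem}\label{geom}
A plane triangulation with bounded degrees that satisfies the conclusion of Proposition \ref{depth} is not amenable.
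\end{lem}

The lemma is purely geometric and is proved in the Appendix.

\subsection{Proof of Proposition \ref{depth}}

Let $\theta=g(T)/\ph<1$. Constants $C$ depend only on $\theta$ and on the maximal degree $\Delta$. The area of a pyramid is at least its number of pieces. So Lemma \ref{super} gives, for every vertex $v$ and every $j$,
\begin{equation}\label{decay}
\sum\{t^P:\ P\text{ a pyramid over $T$ based at $v$, with at least $j$ pieces}\}\le C\theta^j .
\end{equation}
Let $Y$ be a cycle of length $k$, let $\Pi$ be its polygon, and let $\Lambda=\Pi-Y$. Let $s\in\Lambda$ be at distance at least $2r+2$ from $Y$, where $r\ge1$ is an integer. We have to show that $r\le Ck^{3/4}$. We do so by bounding from both sides the mass of the clusters that join $s$ to $Y$.

\paragraph{Step 1. Closing the polygon.}
Let $J$ be a set of $n\ge3$ vertices of $Y$. It cuts $Y$ into $n$ arcs. Outside $\Pi$, add vertices $o_1,\dots,o_n$, and join $o_i$ to all the vertices of the $i$th arc, endpoints included. Join the $o_i$ in a cycle, and triangulate the outer face by the diagonals from $o_1$. The result is a triangulation of the sphere $G_J$. Put $A=A(G_J)$ and $O=\{o_1,\dots,o_n\}$.

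We give $\Pi=G_J-O$ the golden weights of $G_J$. It is convergent by Theorem \ref{finite}. On $\Lambda$ these weights are those of $T$. A vertex $w\in Y\setminus J$ has weight $x^{\deg_\Pi w}$, whatever $J$ is.

We apply Corollary \ref{face} three times to obtain
\begin{equation}\label{three}
\mu_\Pi(J)\le n,\qquad \mu_{\Pi-J}(Y\setminus J)\le k,\qquad Z(\Pi)\le e^nA .
\end{equation}
For the first bound, each vertex of $J$ forms a face with two vertices of $O$. For the second, delete the vertices of each arc in order; each forms a face with the preceding one and a vertex of $O$. For the third, start from $Z(G_J-o_1-o_2)=xA$ and delete $o_3,\dots,o_n$ in order.

\paragraph{Step 2. The lower bound.}
For a non-empty independent set $I\subset O$, let $b_I=t^IZ(G_J-N[I])>0$. The graph $G_J-N[I]$ is convergent and contains $\Lambda$, so $Q_s^{G_J-N[I]}\ge Q_s^\Lambda\ge1$. Apply \eqref{ie} to the set $O$, first in $G_J$ and then in $G_J-s$. Since $Z(G_J-s)=-x^2A$, we get
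\[Z(\Pi)=\sum_Ib_I-(1+x^2)A,\]
\[Z(\Pi-s)=\sum_Ib_I\,Q_s^{G_J-N[I]}-x^2A\ \ge\ Q_s^\Lambda\Big(\sum_Ib_I-x^2A\Big)=Q_s^\Lambda\,\big(Z(\Pi)+A\big).\]
By \eqref{mass}, $\mu_\Pi(\{s\},Y)=\log(Q_s^\Pi/Q_s^\Lambda)$. With \eqref{three}, this yields
\begin{equation}\label{lower}
\mu_\Pi(\{s\},Y)\ge\log(1+e^{-n})\ge\tfrac12e^{-n}.
\end{equation}

\paragraph{Step 3. Choosing $J$.}
The weights on $Y$ differ from those of $T$, so \eqref{decay} says nothing about pyramids that touch $Y$. To control them, we put in $J$ the vertices of $Y$ at which they weigh too much.

Start with any three vertices. As long as some $w\in Y\setminus J$ satisfies $\log Q_w^{\Pi-J}>k^{1/4}$, add it to $J$. The other weights of $\Pi-J$ do not change, so $\mu_{\Pi-J}(Y\setminus J)$ decreases by exactly $\log Q_w^{\Pi-J}$. This mass is non-negative, and initially at most $k$. The procedure therefore stops with
\begin{equation}\label{greedy}
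n\le3+k^{3/4},\qquad \log Q_w^{\Pi-J}\le k^{1/4}\quad\text{for all }w\in Y\setminus J .
\end{equation}
We fix this set $J$.

\paragraph{Step 4. A rough upper bound.}
Let $B$ and $B'$ be the balls of center $s$ and radii $r$ and $r+1$. Both are contained in $\Lambda$. Put $M=\mu_\Pi(B',Y)$. The clusters counted by $M$ fall into three classes.

(a) Those that meet $J$ have total mass at most $n$, by \eqref{three}.

(b) Those that avoid $J$ and contain more than $k^{1/2}$ vertices of $Y$ have total mass at most
\[k^{-1/2}\sum_{w\in Y\setminus J}\mu_{\Pi-J}(\{w\})=k^{-1/2}\sum_{w\in Y\setminus J}\log Q_w^{\Pi-J}\le k^{3/4}.\]

(c) By \eqref{root}, the mass of the remaining ones is at most the weight of the pyramids over $\Pi-J$ that are based in $B'$ and visit between $1$ and $k^{1/2}$ vertices of $Y$. Write such a pyramid as $P_0U$, using (H3) with $W=Y\setminus J$.

The minimal pieces of $U$ occupy a subset of $Y\setminus J$ of size at most $k^{1/2}$. By (H1), \eqref{mass} and \eqref{greedy}, the possible heaps $U$ have total weight at most
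\[\big(1+k\,e^{k^{1/4}}\big)^{k^{1/2}}\le e^{Ck^{3/4}} .\]
The pyramid $P_0$ lies over $\Lambda$, and joins $B'$ to one of the at most $\Delta k$ neighbors $u$ of $Y$. So it has more than $r$ pieces. By \eqref{root}, a cluster $m$ with $j$ pieces and $m_u\ge1$ corresponds to $j\,\nu(m)\le j\,m_u\nu(m)$ pyramids, all bases included. By \eqref{decay}, the pyramids with $j$ pieces that visit $u$ therefore weigh at most $Cj\theta^j$ in total. The mass of class (c) is thus at most
\[C\,k\,e^{Ck^{3/4}}\sum_{j>r}j\,\theta^j .\]
If this quantity exceeds $1$, then $r\le Ck^{3/4}$ and we are done. Otherwise
\begin{equation}\label{M}
M\le n+k^{3/4}+1\le Ck^{3/4}.
\end{equation}

\paragraph{Step 5. The exponential upper bound.}
By \eqref{root}, $\mu_\Pi(\{s\},Y)$ is at most the weight of the pyramids over $\Pi$ that are based at $s$ and leave $B$. Use (H3) with $W$ the complement of $B$. Then $X(P_0)$ is a non-empty subset of $B'$, so $\mu_\Pi(X(P_0))\le\mu_\Lambda(X(P_0))+M$. By (H1) and \eqref{mass},
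\[\mu_\Pi(\{s\},Y)\le\sum_{P_0:\,X(P_0)\ne\emptyset}t^{P_0}e^{\mu_\Pi(X(P_0))}\le e^M\sum_{P_0:\,X(P_0)\ne\emptyset}t^{P_0}e^{\mu_\Lambda(X(P_0))}.\]
By (H3) applied in $\Lambda$, the last sum is the weight of a set of distinct pyramids over $\Lambda$ based at $s$. Each has more than $r$ pieces, because $P_0$ reaches distance $r$ from $s$. By \eqref{decay}, the sum is at most $C\theta^r$.

Comparing with \eqref{lower}, we find $\theta^{-r}\le Ce^{M+n}$. By \eqref{greedy} and \eqref{M}, it follows that $r\le Ck^{3/4}$. \qed

\subsection{Comments}

Amenability cannot be dropped. Suppose that all degrees are at least $7$, and take $t_v=y^{\deg v-1}$ with $y=0.619>x$. Then $t_v\le\frac17(\frac67)^{\deg v-1}$. We have $Z(\Lambda)=Z(\Lambda-v)-t_vZ(\Lambda-N[v])$. Induction on $|\Lambda|$ then gives $Z(\Lambda)\ge\frac67Z(\Lambda-v)>0$ whenever $v$ has a neighbor outside $\Lambda$. So all finite subgraphs are convergent, and $g(T)\le1/y<\ph$.

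We do not know whether $g(T)<\ph$ for every non-amenable $T$ with bounded degrees. Our method also leaves open the subexponential factor in $a_n(s)$. For periodic $T$, one expects the factor $n^{-5/6}$ that Dhar found on the triangular lattice.

\section{The golden gas at positive activity}\label{positive}

In this section all degrees are even, and the activities are $z_v=\ph^{\deg v-1}$. On a finite graph, the gas is the random independent set whose law is proportional to $\prod_{v\in I}z_v$.

On a plane triangulation $T$, call the gas \emph{exponentially mixing} if there are $C,c>0$ with the following property. For all finite sets $S\subset\Lambda$ and any two boundary conditions outside $\Lambda$, the two laws of the gas on $S$ are within total variation distance
\[C\sum_{v\in S}e^{-c\,\mathrm{dist}(v,\,T-\Lambda)}.\]
This condition is usually called weak spatial mixing.

\begin{theo}\label{pos}
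$(i)$ On a triangulation of the sphere with even degrees, every vertex is occupied with probability $1/(1+\ph^2)=(5-\sqrt5)/10$.

$(ii)$ On a doubly periodic plane triangulation with even degrees, the gas is not exponentially mixing.
\end{theo}

For the triangular lattice, $\ph^5$ and $(5-\sqrt5)/10$ are the critical activity and density found by Baxter \cite{Bax}.

\begin{proof}
$(i)$ Theorem \ref{finite} gives the identity $-t_vZ(G-N[v])/Z(G)=1/(1+x^2)$ in $\mathbb Q(\sqrt5)$. Conjugation sends $x$ to $-\ph$. Since $\deg v$ is even, it sends $-t_v$ to $z_v$.

$(ii)$ We compute one probability in two ways. Since the degrees are even, $T$ has a proper $3$-coloring. It is unique up to a permutation of the colors, and hence doubly periodic. The subgraph induced by the first two colors is connected. In its quotient by a long color-preserving translation $\mathbf e$, take a shortest non-contractible cycle, of length $k_0$ say. This cycle lifts to a chordless $\mathbf e$-periodic path $\Gamma$. Let $H$ be the part of $T$ on one side of $\Gamma$, with $\Gamma$ included.

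For large $L$, take the strip of $H$ between $\Gamma$ and a color-preserving translate of $\Gamma$ at distance at least $L$. Form its quotient by $L\mathbf e$, and cap each end with a vertex of the third color. This gives a $3$-colored triangulation of the sphere $G_L$, whose degrees are therefore even. Let $Y$ be the image of $\Gamma$ and $o$ its cap, of degree $k_0L$.

Let $p_L$ be the probability that $Y$ is empty in $G_L-o$. The odds that $o$ is occupied in $G_L$ are $z_o\,p_L$. By $(i)$ they equal $\ph^{-2}$, so
\begin{equation}\label{exact}
-\log p_L=(k_0L+1)\log\ph .
\end{equation}

Now suppose that the gas is exponentially mixing. Multiply the activities on $Y$ by $\zeta\in[0,1]$, and let $\mathbb P_\zeta$ be the resulting law on $G_L-o$. Differentiating the partition function gives
\begin{equation}\label{integral}
-\log p_L=\int_0^1\sum_{w\in Y}z_w\,\mathbb P_\zeta(N[w]\text{ is empty})\,d\zeta .
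\end{equation}
Give $\Gamma\subset H$ the same activities as $Y$. We show that mixing persists up to $\Gamma$, following an idea of Martinelli, Olivieri \& Schonmann \cite{MOS}.

Fix $w\in\Gamma$. Let $D_\rho$ be the set of vertices of $H$ within Euclidean distance $\rho$ of $w$, and let $S_\rho$ be its outer vertex boundary in $H$. Uniformly in $\rho$, the set $S_\rho$ has $O(j+1)$ vertices within distance $j$ of $\Gamma$. Let $\sqrt r\le\rho\le r$. Split $S_\rho$ into the set $S'$ of vertices at distance at least $h$ from $\Gamma$, and the rest $S''$.

Given the configuration on $S_{\rho+\sqrt r}$ and on $\Gamma$, the gas in $D_{\rho+\sqrt r}\setminus\Gamma$ is a finite-volume gas of $T$. If the constant $h$ is large and $r$ is large, any two such laws are within $1/2$ of each other on $S'$. This remains true after averaging over the configuration on $\Gamma\cap D_{\rho+\sqrt r}$. The set $S''$ has bounded size. Given the configuration on $S'$, it is therefore empty with probability at least some $\delta>0$.

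Hence the laws on $S_\rho$ under any two configurations on $S_{\rho+\sqrt r}$ are within $1-\delta/2$ of each other. By the Markov property we may iterate this about $\sqrt r$ times. So the configuration outside $D_r$ changes the probability that $N[w]$ is empty by $O(e^{-c\sqrt r})$, uniformly in $\zeta$.

Around $w$, the graphs $G_L-o$ and $H$ agree up to a distance proportional to $L$. Each probability in \eqref{integral} is thus within $O(e^{-c\sqrt L})$ of a limit that is $\mathbf e$-periodic in $w$. It follows that $-\log p_L=\sigma L+o(1)$ for some constant $\sigma$. This contradicts the constant term $\log\ph$ in \eqref{exact}.
\end{proof}

\section{Appendix}

\subsection*{Proof of Lemma \ref{geom}}

We use a subdivision argument of the kind that is standard for hyperbolic spaces \cite{Gr}. For a finite set $F$ of faces, let $\partial F$ be the set of edges that border exactly one face of $F$. The map $F\mapsto\partial F$ is additive modulo $2$. It is a bijection onto the finite edge sets with all degrees even.

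Let $f(k)=k-k^{4/5}$. On the non-negative integers, $f$ is non-decreasing and superadditive. We prove by induction on $k=|\partial F|$ that
\[|F|\le K f(k)\]
for a suitable constant $K$.

If $\partial F$ is not a single cycle, it is an edge-disjoint union of shorter cycles, and superadditivity applies. If it is a cycle of bounded length, then $|F|$ is bounded, by the hypothesis and the bound on the degrees. We choose $K$ to cover these cases.

Now let $\partial F$ be a long cycle. Divide its vertices into four consecutive arcs, each with at least $k/5$ vertices. Label every vertex of the polygon by the number of a nearest arc. By Sperner's lemma, with the labels $3$ and $4$ merged, some face carries the labels $1$, $2$, and $3$ or $4$. So two opposite arcs are joined by a path $\gamma$ of length $p\le2Ck^{3/4}+1$.

The endpoints of $\gamma$ cut the cycle into two paths, of lengths $\ell_1,\ell_2\ge k/5$. Adding $\gamma$ to each of them modulo $2$, we obtain the boundaries of two sets $F_1,F_2$ whose symmetric difference is $F$. For large $k$ we have $|\partial F_i|\le\ell_i+p<k$. Since $(1/5)^{4/5}+(4/5)^{4/5}>1.1$,
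\[|F|/K\le f(\ell_1+p)+f(\ell_2+p)\le k+2p-1.1\,k^{4/5}\le f(k)\]
for large $k$. This completes the induction.

Finally, let $X$ be a finite set of vertices, and let $F$ be the set of faces with a corner in $X$. Then $|F|\ge|X|$, and every edge of $\partial F$ has both endpoints in $N[X]\setminus X$. Hence $|X|\le K\Delta\,|N[X]\setminus X|$, and $T$ is not amenable. \qed

\end{document}
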